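# Cleanness, parity and classification of unipotent character sheaves

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $G$ be a reductive group, connected or not, over an algebraically closed field $\mathbf k$, and let $D$ be one of its connected components. In [L4] Lusztig classified the unipotent character sheaves on $D$, excluding characteristic 2 when $G^0$ has a factor of type $E_8$ or $F_4$. His result has two parts. The first, [L4, Theorem 46.25], asserts cleanness and the parity property. The second, [L4, 46.27(a)], is the parametrization by two-sided cells. We give new proofs of both, in every characteristic (Theorem 3.4, Theorem 4.6 and 4.7). Cleanness is obtained for all cuspidal character sheaves, unipotent or not.

The proof in [L4] treats the simple groups one at a time. It rests on the classification of cuspidal local systems and on the connected case ([L2, IV, V], [Sh], [Os]). The connected cases left open were settled in [L5], with some computer calculation. Even for Lie algebras, the treatments of cleanness in [RR] and [Gu] use a fact about central characters that is checked case by case. I know of no earlier uniform proof.

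Our arguments never refer to the type of $G$, and use no statement of [L4]. The results on character sheaves that we quote are stated in 1.2 and 4.4. We also quote Spaltenstein's dimension formula and, in the last step 4.7, the classification of unipotent representations of finite groups. These two were proved by case analysis, and [L4] draws on them too.

The sections are as follows. §1 collects standard material. In §2 cleanness comes from two incompatible estimates. For a semisimple group, cuspidality forces certain cohomology groups either to vanish or to span a range of degrees of length at least $\dim G$. On the boundary of the support, Artin's vanishing theorem gives a shorter range.

In §3 we prove parity. Choosing a shortest Weyl group element, showing that it is elliptic and applying the hard Lefschetz theorem is a method of [L5, 2.3, 3.3]. There it is combined with an affineness theorem. We use instead the fact that an ample line bundle becomes torsion, an idea from the theory of Deligne–Lusztig varieties ([DL, §9], [Ha]). The congruence $l(w)\equiv r$ and the reduction to cuspidal objects in 3.4 also appear in [L4, 44.14, 44.15].

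In §4 we match unipotent character sheaves with unipotent representations by Tits' deformation argument. The algebra that we deform is the quantum horizontal trace [BPW] of the Hecke category. For traces of this category see [BN], [GHW], [GRV]. The closest work is that of Eteve [Et], who uses a family of traces and Tits' theorem to compare different prime powers $t=q$. We pass to $t=1$, where the family is not flat. A different comparison, through cells and categorical centres, is due to [BFO] and [L6]; see also [Re].

*Notation.* Sheaves have coefficients in $\bar{\mathbf Q}_l$. We write ${}^pH^i$ for perverse cohomology, $(A:M)$ for a multiplicity, $\mathbb D$ for Verdier duality and $\operatorname{Hom}^*$ for the graded space of morphisms. A simple perverse sheaf *occurs* in $K$ if it is a constituent of some ${}^pH^iK$.

## Contents

1. Preliminaries
2. Cleanness
3. Parity
4. Comparison with unipotent representations

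## 1. Preliminaries

**1.1.** Let $\mathcal B$ be the flag variety of $G^0$, and put $\nu=\dim\mathcal B$, $n=\dim D$. Let $(W,I)$ be the Weyl group and $O_w\subset\mathcal B^2$ the orbit indexed by $w$. The component $D$ induces an automorphism $\epsilon$ of $(W,I)$. Let $r$ be the number of its orbits on $I$. The variety
$$Y_w=\{(g,B)\in D\times\mathcal B;\ (B,gBg^{-1})\in O_w\}$$
is smooth of dimension $n+l(w)$. Let $K_w$ and $\bar K_w$ be the direct images with compact support on $D$ of $\bar{\mathbf Q}_l$ on $Y_w$ and of $IC(\bar Y_w)$. Here $IC$ is normalized to be $\bar{\mathbf Q}_l$ on the open part. Since $IC(\bar Y_w)$ is pulled back from $\bar O_w$, we have:

(a) *The cone of the natural map $K_w\to\bar K_w$ is an iterated extension of shifts of the $K_y$, $y<w$.*

Thus the same simple perverse sheaves occur in the $K_w$ and in the $\bar K_w$. They are the *unipotent character sheaves*. By the decomposition theorem, $\bar K_w$ is a direct sum of shifts of them. We set $\chi_A(w)=\sum_i(-1)^i(A:{}^pH^iK_w)$.

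**1.2.** Call $A$ *strongly cuspidal* if $H^*_c(gU_P,A)=0$ for each proper parabolic subgroup $P$ of $G^0$ and each $g\in D$ normalizing $P$. Let $\mathcal Z$ be the identity component of the group of central elements of $G^0$ that commute with $D$. We quote the following from the basic theory in [L3].

(a) *A character sheaf is cuspidal if and only if it is strongly cuspidal* [L3, 31.15]. *In that case its support is the closure of one orbit $S$ of $\mathcal Z\times G^0$, and it is equivariant for the action $(z,x):g\mapsto z^axgx^{-1}$, for some $a\ge1$.*

Such an $A$ is called *clean* if $A|_{\bar S-S}=0$.

(b) *A unipotent character sheaf $A$ is a direct summand of $\operatorname{ind}_{D'}^DA'$, for some $D'=N_DP/U_P$ and some cuspidal unipotent character sheaf $A'$ on $D'$. Moreover $\dim\operatorname{supp}A=\dim\operatorname{supp}A'+2\dim U_P$* [L3, 3.13(b), 6.7, 29.14, 30.9, 31.14].

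Suppose that $P$ has type $J=\epsilon(J)$ and $w\in W_J$. Base change gives
$$\operatorname{ind}_{D'}^D(\bar K_w^{D'})=\bar K_w[2\dim U_P].\tag{c}$$
The left adjoint of induction is parabolic restriction, which kills strongly cuspidal sheaves if $J\ne I$. Hence:

(d) *If $J\neq I$ is $\epsilon$-stable and $w\in W_J$, no cuspidal character sheaf occurs in $K_w$.*

Spaltenstein's formula [Sp, Ch. II] reads as follows.

(e) *If $G^0$ is semisimple and $g\in D$, the class of $g$ has codimension $r+2\dim\mathcal B^g$ in $D$.*

**1.3.** Let $\mathcal Z'$ be the connected centre of $G^0$. The complexes $K_w,\bar K_w$ are pulled back along $D\to D/\mathcal Z'$, a smooth map with connected fibres. Pullback gives a bijection of unipotent character sheaves which preserves cuspidality. It raises perverse degrees and dimensions of supports by $\dim\mathcal Z'$.

So, except in §2, we may take $G^0$ semisimple. Choose $d\in D$ whose action on $G^0$ preserves a pinning, with Borel subgroup $B^*=TU$. We denote this action by $\epsilon$ as well. Then $g\mapsto gd$ identifies $G^0$, under $\epsilon$-twisted conjugation, with $D$.

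The pair $(G^0,\epsilon)$ is defined over $\mathbf Z$. Statements about multiplicities can therefore be checked over $\bar{\mathbf F}_q$, by [BBD, §6.1]. Here $q$ is a power of the characteristic of $\mathbf k$, or of a large prime if that characteristic is 0. Over $\bar{\mathbf F}_q$ we let $F$ be the split Frobenius map.

**1.4.** Let $\mathbb H$ be the stack $G^0\backslash\mathcal B^2$. Complexes on $\mathbb H$ have the convolution
$$(X*Z)_{B,C}=R\Gamma(B'\in\mathcal B;\ X_{B,B'}\otimes Z_{B',C}).$$
Let $\Delta_w$ be the constant sheaf on $O_w$ extended by zero, and let $L_w=IC(\bar O_w)$. The Grothendieck ring is $\mathbf Z[W]$, with $[\Delta_w]=w$.

Let $\phi$ be $\epsilon$ or, over $\bar{\mathbf F}_q$, any $\epsilon F^m$ with $m\geq0$. Put $g\cdot B=g\phi(B)g^{-1}$. On $G^0\times\mathcal B$ define $\pi(g,B)=g$ and $\mu(g,B)=(B,g\cdot B)$. We view $\pi,\mu$ as maps of quotient stacks, $G^0$ acting on itself by $\phi$-twisted conjugation. Put $\operatorname{ch}=\pi_!\mu^*$. There is an isomorphism
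$$\operatorname{ch}(X*Z)\cong\operatorname{ch}(\phi^*Z*X).\tag{a}$$
Indeed, both sides are the direct image under $(g,B,B')\mapsto g$ of the complex with stalks $X_{B',g\cdot B}\otimes Z_{g\cdot B,g\cdot B'}$. This isomorphism is natural in $X,Z$ and compatible with convolution in $Z$.

For $\phi=\epsilon$ we have $\operatorname{ch}\Delta_w=K_w$ and $\operatorname{ch}L_w=\bar K_w$. In the Grothendieck group, (a) then gives
$$\chi_A(zw\epsilon(z)^{-1})=\chi_A(w)\qquad(z,w\in W).\tag{b}$$

## 2. Cleanness

**2.1.** In this section $\Gamma$ is the derived group of $G^0$, $T$ is a maximal torus of $\Gamma$, and $D_1\subset D$ is a coset of $\Gamma$. We let $\Gamma$ act on $D_1$ by conjugation. The variety $D_1$ is smooth and affine, of dimension $n_1=\dim\Gamma$. We begin with a lower bound.

(a) *Let $\mathcal C\neq0$ be a bounded $\Gamma$-equivariant complex on a point, with $H^*_\Gamma(\mathcal C)$ finite dimensional. Then $H^i(\mathcal C)\ne0$ for two values of $i$ that differ by at least $n_1$.*

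Use the Leray spectral sequence of the universal $\Gamma$-bundle,
$$E_2^{i,j}=H^i_\Gamma(\mathcal C)\otimes H^j(\Gamma)\ \Rightarrow\ H^{i+j}(\mathcal C).$$
It shows that $H^*_\Gamma(\mathcal C)\neq0$. Let $b\le b'$ be the lowest and highest degrees of this space. As $\Gamma$ is semisimple, the lowest and highest degrees of $H^*(\Gamma)$ are $0$ and $n_1$. No nonzero differential enters or leaves the corners $(b,0)$ and $(b',n_1)$. So $H^b(\mathcal C)$ and $H^{b'+n_1}(\mathcal C)$ are nonzero, which proves (a).

**2.2.** Let $A$ be a $\Gamma$-equivariant perverse sheaf on $D_1$. Assume that $H_c^*(gU_P,A)=0$ whenever $P$ is a proper parabolic subgroup of $\Gamma$ normalized by $g\in D_1$.

(a) *For any bounded equivariant complex $A'$ on $D_1$, the complex $\mathcal C=R\Gamma_c(D_1,A\otimes A')$ has finite dimensional $H^*_\Gamma(\mathcal C)$.*

For a $T$-equivariant complex $K$ on an affine $T$-variety $Y$, let $H^*_{T,c}(Y,K)$ be the $T$-equivariant cohomology of $R\Gamma_c(Y,K)$. This is a finitely generated module over the ring of polynomial functions on $\mathfrak t=X_*(T)\otimes\bar{\mathbf Q}_l$. Since $H^*_\Gamma(\mathcal C)$ embeds in $H^*_{T,c}(D_1,A\otimes A')$, it suffices to show that the latter vanishes after localization at any nonzero $\xi\in\mathfrak t$.

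Let $T_\xi\ne1$ be the smallest subtorus with $\xi\in X_*(T_\xi)\otimes\bar{\mathbf Q}_l$. The localization theorem (cf. [GKM, 6.2]) gives
$$H^*_{T,c}(Y,K)_\xi\cong H^*_{T,c}(Y^{T_\xi},K)_\xi.\tag{b}$$
Indeed, $Y-Y^{T_\xi}$ is a finite union of pieces on which the connected stabilizer is a fixed torus $T'\not\supset T_\xi$. A character trivial on $T'$ and nonzero at $\xi$ acts nilpotently on the cohomology of such a piece.

Choose a nontrivial cocharacter of $T_\xi$, and let $P$ be the parabolic subgroup of $\Gamma$ that it defines. It is proper because $\Gamma$ is semisimple. Every element of $D_0=D_1^{T_\xi}$ normalizes $P$. Let $T$ act by conjugation on $Y=D_0\times U_P$, and let $K$ be the complex on $Y$ with stalks $A_{gu}\otimes A'_g$. By our assumption on $A$, the direct image with compact support of $K$ on $D_0$ is zero. Hence $H^*_{T,c}(Y,K)=0$. As $Y^{T_\xi}=D_0\times\{1\}$, two applications of (b) give
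$$H^*_{T,c}(D_1,A\otimes A')_\xi\cong H^*_{T,c}(D_0,A\otimes A')_\xi\cong H^*_{T,c}(Y,K)_\xi=0.$$
This establishes (a).

**2.3.** Keep the assumption of 2.2.

(a) *If $Y\subset D_1$ is closed and $\Gamma$-stable, and $A|_Y$ lies in perverse degrees $\le-1$, then $A|_Y=0$.*

Let $A'$ be an equivariant perverse sheaf supported on $Y$, and put $\mathcal C=R\Gamma_c(D_1,A\otimes A')$. By duality,
$$H^i(\mathcal C)^*=\operatorname{Hom}(A|_Y,\mathbb DA'[-i]).\tag{b}$$
This is zero for $i\ge0$, by the hypothesis on $A|_Y$.

On the other hand, $A\otimes A'$ is the restriction of the perverse sheaf $A\boxtimes A'$ to the diagonal, which is locally defined by $n_1$ equations. So it lies in perverse degrees $\ge-n_1$ [BBD, 4.1.10]. Since $D_1$ is affine, Artin's theorem [BBD, 4.1.2] gives $H^i(\mathcal C)=0$ for $i<-n_1$.

Thus $\mathcal C$ lies in degrees $[-n_1,-1]$. By 2.1(a) and 2.2(a), $\mathcal C=0$.

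If $A|_Y$ were nonzero, we could take $A'=\mathbb D\,{}^pH^i(A|_Y)$, with $i$ the top perverse degree of $A|_Y$. The truncation map would then be a nonzero element of (b). This contradiction proves (a).

**2.4.** We deduce:

(a) *Every cuspidal character sheaf $A$ on $D$ is clean.*

The quotient $\Gamma\backslash D$ is a torsor under the torus $G^0/\Gamma$, on which $D$ induces an automorphism of finite order. This torus is generated by the image of $\mathcal Z$ and the commutators with $D$. So the action in 1.2(a) is transitive on $\Gamma\backslash D$. It follows that, on complexes equivariant for this action, restriction to a coset $D_1$ followed by the shift $[n_1-n]$ is exact for the perverse t-structure.

Apply this to $A$ and to $A|_{\bar S-S}$, which lies in perverse degrees $\le-1$ because $A$ is an intermediate extension from $S$. By 1.2(a), the hypotheses of 2.3(a) hold for $A|_{D_1}[n_1-n]$ and $Y=(\bar S-S)\cap D_1$. Since $D_1$ is arbitrary, (a) follows.

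## 3. Parity

**3.1.** We take $G^0$ semisimple, as 1.3 permits.

(a) *If $A$ is a constituent of ${}^pH^i\bar K_w$ and of ${}^pH^j\bar K_{w'}$, then $i\equiv j\bmod2$.*

We work over $\bar{\mathbf F}_q$. Choose a reduced expression $w=s_1\cdots s_a$. Let $\tilde Y$ be the variety of all $(g,B_0,\dots,B_a)$ with $g\in D$, $(B_{h-1},B_h)\in\bar O_{s_h}$ and $B_a=gB_0g^{-1}$. It is a resolution of $\bar Y_w$. So the direct image $K$ of $\bar{\mathbf Q}_l$ under $\tilde Y\to D$ has $\bar K_w$ as a direct summand. Define $\tilde Y'$ and $K'$ in the same way from $w'$, using Borel subgroups $B'_0,\dots,B'_b$.

By the decomposition theorem, the Frobenius-equivariant map
$$\operatorname{Hom}^{j-i}(K,K')\to\operatorname{Hom}({}^pH^iK,{}^pH^jK')$$
is onto. Its target is nonzero and pure of weight $j-i$. Up to a Tate twist, its source is dual to a cohomology group with compact support of $\mathcal Y=\tilde Y\times_D\tilde Y'$. It therefore suffices to show that all weights in $H_c^*(\mathcal Y)$ are even.

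Partition $\mathcal Y$ by the relative positions of all pairs $(B_h,B'_0)$ and $(B_a,B'_h)$. On a nonempty piece, choose the coordinates in the order
$$B_0,\ B'_0,\ B_1,\dots,B_a,\ B'_1,\dots,B'_b,\ g.$$
Then $B_0$ runs through $\mathcal B$, each later Borel subgroup runs through an affine space, and $g$ runs through a coset of $B_0\cap B'_0$. The piece is thus built from $\mathcal B$ by affine space bundles and one $T$-torsor. By the Gysin sequences its weights are even. This proves (a).

**3.2.** In 3.2 and 3.3, $A$ is a cuspidal unipotent character sheaf, and $w$ has minimal length among the elements such that $A$ occurs in $K_w$. By 1.1(a):

(a) *$A$ occurs in neither the kernel nor the cokernel of ${}^pH^iK_w\to{}^pH^i\bar K_w$, for any $i$.*

Let $V=X^*(T)\otimes\mathbf Q$. We claim:

(b) *$w\epsilon$ fixes no nonzero vector of $V$.*

By (a) and 3.1(a), there is no cancellation in the sum defining $\chi_A(w)$. So $\chi_A(w)\neq0$. If (b) fails, some $W$-conjugate $w'\epsilon$ of $w\epsilon$ fixes a dominant vector $v\ne0$. Then $\epsilon v$ is dominant and $W$-conjugate to $v$, so $\epsilon v=v=w'v$. The stabilizer of $v$ is a subgroup $W_J$ with $J\ne I$ and $\epsilon(J)=J$, and it contains $w'$. Now 1.4(b) and 1.2(d) give $\chi_A(w)=\chi_A(w')=0$, a contradiction.

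**3.3.** Next we locate $A$ in $\bar K_w$.

(a) *$A$ is a constituent of ${}^pH^i\bar K_w$ only for $i=n+l(w)$.*

We have $Y_w=G^0\times^{B^*}U\dot wdTU$. For $\lambda\in X^*(T)$, the function $u\dot wd\,\tau u'\mapsto\lambda(\tau)$ on $U\dot wdTU$ vanishes nowhere. Under conjugation by $B^*$ it transforms by the character $w\epsilon\lambda-\lambda$. So the line bundle on $\mathcal B$ attached to this character becomes trivial on $Y_w$. By 3.2(b) these characters span $V$. Hence the Chern class $\eta$ of an ample line bundle on $\mathcal B$ is zero in $H^2(Y_w,\bar{\mathbf Q}_l)$, and it acts as zero on $K_w$.

It follows that $\eta:{}^pH^i\bar K_w\to{}^pH^{i+2}\bar K_w$ kills the image of ${}^pH^iK_w$. By 3.2(a) it kills the $A$-isotypic part. But $\eta$ is relatively ample for $\bar Y_w\to D$. The hard Lefschetz theorem [BBD, 5.4.10] gives isomorphisms
$$\eta^j:{}^pH^{n+l(w)-j}\bar K_w\xrightarrow{\ \sim\ }{}^pH^{n+l(w)+j}\bar K_w\qquad(j>0).$$
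So $A$ is a constituent of neither side, as (a) asserts.

**Theorem 3.4.** *Let $G$, $D$ and the characteristic of $\mathbf k$ be arbitrary.*

(a) *Every cuspidal character sheaf on $D$ is clean.*

(b) *If $A$ is a unipotent character sheaf on $D$ and $(A:{}^pH^i\bar K_w)\ne0$, then $i\equiv\dim\operatorname{supp}A\bmod 2$.*

Part (a) is 2.4(a). By 3.1(a), it is enough to check (b) for one pair $(w,i)$ with nonzero multiplicity.

Suppose first that $A$ is cuspidal. We may take $G^0$ semisimple, and we choose $w$ as in 3.2. The orthogonal transformation $w\epsilon$ of $V$ has no eigenvalue 1, so its determinant is $(-1)^{|I|}$. Since $\det\epsilon=(-1)^{|I|-r}$, we get $l(w)\equiv r\bmod 2$. The support of $A$ is the closure of a single class. So 3.3(a) and 1.2(e) give
$$i=n+l(w)\equiv n-r\equiv\dim\operatorname{supp}A\bmod2.$$

In general, take $A'$ as in 1.2(b). Some $A'[-i']$ is a summand of some $\bar K_w^{D'}$, and $i'\equiv\dim\operatorname{supp}A'$ by the cuspidal case. By 1.2(c), $A[-i'-2\dim U_P]$ is a summand of $\bar K_w$. The dimension formula in 1.2(b) finishes the proof. ∎

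## 4. Comparison with unipotent representations

**4.1.** Until 4.6 we assume that $G^0$ is semisimple and $\mathbf k=\bar{\mathbf F}_q$. Let $\mathcal S$ be the category of direct summands of finite sums of products $L_{s_1}*\dots*L_{s_a}$ on $\mathbb H$, with morphisms $\operatorname{Hom}^*$. It contains the $L_w$, and each of its objects is a sum of even shifts of them. Put $L=\bigoplus_wL_w$ and $\mathcal E=\operatorname{End}^*(L)$.

The morphisms between two such products form the equivariant Borel–Moore homology of a variety paved by affine spaces. So morphism spaces in $\mathcal S$ are evenly graded and finite over $H^*_T(\mathrm{pt})$, and Frobenius acts in degree $2j$ by $q^j$.

Let $\Lambda=\bar{\mathbf Q}_l[t,t^{-1}]$. Define a monoidal functor $\sigma$ on $\Lambda\otimes\mathcal S$ by $\sigma Z=\epsilon^*Z$, and $\sigma a=t^j\epsilon^*a$ for $a$ of degree $2j$. Under the natural isomorphisms $F^*Z\cong Z$, its specialization at $t=q^m$ is $\phi^*$, where $\phi=\epsilon F^m$ and $m\ge0$.

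**4.2.** Let $\mathcal A$ be the quotient of $\bigoplus_{Z\in\mathcal S}\Lambda\otimes\operatorname{Hom}^*(\sigma Z*L,\,L*Z)$ by the relations
$$f\circ(\sigma a*1)=(1*a)\circ f\qquad(f:\sigma Z'*L\to L*Z,\quad a:Z\to Z').\tag{a}$$
As $L$ generates $\mathcal S$, we get the same quotient by using only $Z=Z'=L$. So each graded piece of $\mathcal A$ is finite over $\Lambda$.

The product of $f':\sigma Z'*L\to L*Z'$ and $f:\sigma Z*L\to L*Z$ is defined as $(f'*1_Z)\circ(1_{\sigma Z'}*f)$. This makes $\mathcal A$ an evenly graded $\Lambda$-algebra. Taking $Z=L_1$, the projections $L\to L_w$ give idempotents $1_w\in\mathcal A$. We write $\mathcal A_c=\mathcal A/(t-c)$.

Fix $m\ge0$, so that $\sigma=\phi^*$. Let $Z^\vee$ be $R\mathcal Hom(Z,\bar{\mathbf Q}_l[2\nu](\nu))$ with the two factors of $\mathcal B^2$ exchanged. Then $Z^\vee*(-)$ is right adjoint to $Z*(-)$. The counit $Z*Z^\vee\to L_1$ restricts to the diagonal, evaluates, and integrates over $\mathcal B$.

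An element $f$ as above corresponds to a map $\tilde f:L\to(\sigma Z)^\vee*L*Z$. Using 1.4(a) and the counit, let $\theta(f)$ be the composite
$$\operatorname{ch}L\xrightarrow{\operatorname{ch}\tilde f}\operatorname{ch}((\sigma Z)^\vee*L*Z)\cong\operatorname{ch}(\sigma Z*(\sigma Z)^\vee*L)\to\operatorname{ch}L.$$
The isomorphisms 1.4(a) and the counits are natural and compatible with convolution in $Z$. So $\theta$ respects (a) and products; this is the universal property of the horizontal trace [BPW]. We obtain a homomorphism of graded algebras
$$\theta:\mathcal A_{q^m}\to\operatorname{End}^*(\operatorname{ch}L),$$
where morphisms are taken in the equivariant derived category.

**4.3.** The *pure part* of a graded Frobenius module is the sum over $i$ of its parts of degree $i$ and weight $i$. Call the module *high* if its part of degree $i$ has weights $\ge i$ for all $i$.

(a) *For every $m\ge0$, $\theta$ is an isomorphism onto the pure part of $\operatorname{End}^*(\operatorname{ch}L)$.*

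For a complex $\mathcal F$ on $\mathbb H\times\mathbb H$, define $\mathcal F\star L$ on $\mathbb H$ by
$$(\mathcal F\star L)_{B,C}=R\Gamma\big((B',C')\in\mathcal B^2;\ \mathcal F_{(B,B'),(C',C)}\otimes L_{B',C'}\big).$$
That is, we pull $\mathcal F\boxtimes L$ back along the smooth map $G^0\backslash\mathcal B^4\to\mathbb H^3$, and push it forward along a proper map. Put $\Phi(\mathcal F)=\operatorname{Hom}^*(L,\mathcal F\star L)$.

Define $\gamma:\mathbb H\to\mathbb H\times\mathbb H$ by $\gamma(B,B')=((B,B'),(\phi B',\phi B))$, and put $\delta=\gamma_*\bar{\mathbf Q}_l[2\nu](\nu)$. The base change of $\gamma$ to $G^0\backslash\mathcal B^4$ is the stack of triples $(g,B,B')$, with $C=g\cdot B$ and $C'=g\cdot B'$. Smooth base change gives $\delta\star L=\mu_*\pi^!\pi_!\mu^*L$. Hence
$$\Phi(\delta)=\operatorname{End}^*(\operatorname{ch}L).$$

Take $Z=L$, and put $Q=(\sigma Z)^\vee\boxtimes Z$ and $h(\mathcal F)=\operatorname{Hom}^*(Q,\mathcal F)$. Adjunction for $\gamma$ gives $h(\delta)=\operatorname{End}^*(\sigma Z)=\mathcal E$. The identity corresponds to the evaluation map $\mathrm{ev}:Q\to\delta$. By the Künneth formula $h(Q)=\mathcal E\otimes\mathcal E$, and $h(\mathrm{ev})$ is multiplication.

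We also have $\Phi(Q)=\operatorname{Hom}^*(\sigma Z*L,L*Z)$, which is pure. The map $\Phi(\mathrm{ev})$ is $f\mapsto\theta(f)$. Indeed, both are obtained from $\tilde f$ by restricting to $C=g\cdot B$, $C'=g\cdot B'$, pairing $(\sigma Z)^\vee_{B,B'}$ with $Z_{g\cdot B',g\cdot B}$, and integrating over $B$.

We need the following fact about mixed complexes $\mathcal F$.

(b) *If $h(\mathcal F)$ is high, so is $\Phi(\mathcal F)$.*

The complex $Q$ contains a shift of every simple perverse sheaf on $\mathbb H\times\mathbb H$. By the weight filtration, $\operatorname{Hom}^*(\mathcal F_0,\mathcal F)$ is then high for every $\mathcal F_0$ of weights $\le0$. Take for $\mathcal F_0$ the constant sheaf of an orbit, extended by zero. We find that the $!$-restriction of $\mathcal F$ to the orbit has high $T\times T$-equivariant cohomology at a point. By the Gysin sequences, its ordinary stalk is high too. So $\mathcal F$ has weights $\ge0$. The same is then true of $\mathcal F\star L$, and (b) follows.

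Now form a distinguished triangle $\delta'\to Q\to\delta$ over $\mathbf F_q$. Then $h(\delta')$ is the kernel of multiplication $\mathcal E\otimes\mathcal E\to\mathcal E$. As a module over $\operatorname{End}^*(Q)$, it is generated by the elements $a\otimes1-1\otimes a$, where $a$ runs through a finite set of homogeneous generators of the algebra $\mathcal E$.

These elements are Frobenius eigenvectors. So they define a map $Q_1\to\delta'$ over $\mathbf F_q$ [BBD, 5.1.2], where $Q_1$ is a finite sum of complexes $Q[-2j](-j)$. Complete it to a triangle $\delta''\to Q_1\to\delta'$. As $h(Q_1)\to h(\delta')$ is onto, $h(\delta'')$ embeds in $h(Q_1)$.

Thus $h(\delta')$ and $h(\delta'')$ are pure. By (b), the groups $\Phi^{i+1}(\delta')$ and $\Phi^{i+1}(\delta'')$ have no part of weight $i$. The long exact sequences of the two triangles now give an exact sequence
$$\Phi(Q_1)\to\Phi(Q)\to\Phi(\delta)^{\mathrm{pure}}\to0.$$
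The image of the first map is spanned by the relations 4.2(a). This proves (a).

**4.4.** Let $m\ge1$, and let $G^\phi$ be the finite group of fixed points of $\phi$ on $G^0$. By Lang's theorem, $\operatorname{ch}$ takes values in complexes of $G^\phi$-modules. It takes $\Delta_w$ to $R\Gamma_c(X_w)$, where $X_w$ is the Deligne–Lusztig variety. It takes $L_w$ to the intersection cohomology of $\bar X_w$, which is pure. So 4.3(a) gives
$$\mathcal A_{q^m}=\prod_\rho\operatorname{End}(M_\rho),\qquad M_\rho=\bigoplus_{w,i}\operatorname{Hom}_{G^\phi}(\rho,IH^i(\bar X_w)),\tag{a}$$
where $\rho$ runs through the unipotent representations of $G^\phi$.

Let $m=0$. By the decomposition theorem, $\operatorname{End}^*(\operatorname{ch}L)$ maps onto
$$\mathcal M=\prod_A\operatorname{End}(M_A),\qquad M_A=\bigoplus_{w,i}\operatorname{Hom}(A,{}^pH^i\bar K_w),$$
where $A$ runs through the unipotent character sheaves. As $\mathcal M$ is pure, 4.3(a) shows that $\mathcal A_1\to\mathcal M$ is onto.

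We now compare dimensions. Put $R_w=\sum_i(-1)^iH^i_c(X_w)$ and $n_{x,y}=|\{z\in W;\ zx\epsilon(z)^{-1}=y\}|$. We quote two orthogonality relations:
$$\sum_\rho\langle\rho,R_x\rangle\langle\rho,R_y\rangle=n_{x,y},\qquad\sum_A\chi_A(x)\chi_A(y)=n_{x,y}.\tag{b}$$
The first is [DL, 6.8]. The second holds whenever the cuspidal character sheaves on all $N_DP/U_P$ are clean, hence always by 2.4(a). More precisely, under that hypothesis [L3, 34.19, 35.18(g), 35.22] give rational numbers $b_{A,E}$ with
$$\chi_A(x)=\sum_Eb_{A,E}\operatorname{tr}(x\epsilon,E),\qquad\sum_Ab_{A,E}b_{A,E'}=\delta_{E,E'}.$$
Here $E,E'$ run through the $\epsilon$-stable irreducible representations of $W$, each with a fixed rational extension to $W\rtimes\langle\epsilon\rangle$. The orthogonality of characters on the coset $W\epsilon$ then gives the second relation in (b).

Write $[L]=\sum_yc_y\,y$ in $\mathbf Z[W]$. Since $\mathcal A$ is evenly graded, each $M_\rho$ and each $M_A$ lives in degrees of one parity. Hence $\dim M_\rho=|\sum_yc_y\langle\rho,R_y\rangle|$ and $\dim M_A=|\sum_yc_y\chi_A(y)|$. By (b):

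(c) *$\mathcal M$ and all the $\mathcal A_{q^m}$, $m\ge1$, have the same dimension $N=\sum_{x,y}c_xc_yn_{x,y}$.*

**4.5.** Let $\bar{\mathcal A}$ be the quotient of $\mathcal A$ by its $\Lambda$-torsion.

(a) *$\bar{\mathcal A}$ is free of rank $N$ over $\Lambda$, and $\bar{\mathcal A}_q=\mathcal A_q$.*

By 4.4(a), each $\mathcal A_{q^m}$ with $m\geq1$ lives in degrees $[-2\nu,2\nu]$. So $\bar{\mathcal A}$ lives in those degrees and is free of finite rank. In those degrees the torsion of $\mathcal A$ is supported at finitely many values of $t$. Hence $\bar{\mathcal A}_{q^m}=\mathcal A_{q^m}$ for large $m$, and the rank is $N$. The surjection $\mathcal A_q\to\bar{\mathcal A}_q$ is then bijective by 4.4(c). This proves (a).

In particular $\bar{\mathcal A}_q$ is semisimple. So the trace form of the regular representation of $\bar{\mathcal A}$ has nonzero discriminant. This form is homogeneous of degree 0. We use it to show:

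(b) *$\bar{\mathcal A}_1=\mathcal M$, as quotients of $\mathcal A_1$.*

By 4.3(a), $\mathcal A_1$ is a subalgebra of $\operatorname{End}^*(\operatorname{ch}L)$. So in degree 0 the kernel of $\mathcal A_1\to\mathcal M$ is nilpotent. We can therefore write $1\in\mathcal A_1$ as a sum of orthogonal idempotents $e_\alpha$ of degree 0 with primitive images in $\mathcal M$. The summand of $\operatorname{ch}L$ cut out by $e_\alpha$ is $A_\alpha[-i_\alpha]$, with $A_\alpha$ simple.

The part of degree $j$ of $e_\alpha\mathcal A_1e_\beta$ lies in $\operatorname{Ext}^{j-i_\alpha+i_\beta}(A_\beta,A_\alpha)$. It is zero for $j<i_\alpha-i_\beta$. The kernel of $\mathcal A_1\to\mathcal M$ is the sum of the parts with $j>i_\alpha-i_\beta$.

Let $\mathcal O=\bar{\mathbf Q}_l[[t-1]]$. Lift the images of the $e_\alpha$ in $\bar{\mathcal A}_1$ to orthogonal idempotents of degree 0, with sum 1, in $\bar{\mathcal A}_{\mathcal O}=\mathcal O\otimes_\Lambda\bar{\mathcal A}$. The free $\mathcal O$-module $e_\alpha\bar{\mathcal A}_{\mathcal O}e_\beta$ has degrees $\ge i_\alpha-i_\beta$, since its reduction does. Over the fraction field, the trace form makes it dual to $e_\beta\bar{\mathcal A}_{\mathcal O}e_\alpha$, whose degrees are $\ge i_\beta-i_\alpha$. So it is concentrated in degree $i_\alpha-i_\beta$.

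Hence the kernel of $\mathcal A_1\to\mathcal M$ maps to zero in $\bar{\mathcal A}_1$. Thus $\bar{\mathcal A}_1$ is a quotient of $\mathcal M$. Both have dimension $N$, and (b) follows.

**Theorem 4.6.** *Let $G,D,\mathbf k$ be arbitrary, and let $q$ be as in 1.3. Let $G^\phi$ be the finite group attached to the root datum of $G^0/\mathcal Z'$ and to $\phi=\epsilon F$. There is a bijection $A\mapsto\rho_A$ from the unipotent character sheaves on $D$ to the unipotent representations of $G^\phi$, both up to isomorphism, such that for all $w$ and $i$*
$$(A:{}^pH^{n+i}\bar K_w)=(\rho_A:IH^i(\bar X_w)),\qquad(-1)^n\chi_A(w)=\langle\rho_A,R_w\rangle.$$

By 1.3 we may work in the setting of 4.1. By 4.5, the free $\Lambda$-algebra $\bar{\mathcal A}$ has split semisimple fibres at $t=1$ and $t=q$. Their simple modules are the $M_A$ and the $M_\rho$.

We apply Tits' argument. At either point, lift primitive idempotents of degree 0 to the completion. The graded projective modules that they generate give all the simple modules of $\bar{\mathcal A}$ over an algebraic closure of $\bar{\mathbf Q}_l(t)$. The graded dimensions of their pieces cut out by the $1_w$ are the same as in the special fibre. A grading on a simple module is unique up to a shift. So we obtain a bijection $A\mapsto\rho_A$ and integers $c(A)$ with
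$$(A:{}^pH^{c(A)+i}\bar K_w)=(\rho_A:IH^i(\bar X_w))\quad\text{for all }w,i.$$
By the hard Lefschetz theorem, the multiplicities of $A$ are symmetric about the degree $n+l(w)$, and those of $\rho_A$ about $l(w)$. Hence $c(A)=n$. The second formula follows by taking alternating sums, since the $[L_w]$ form a basis of $\mathbf Z[W]$. ∎

**4.7.** It remains to name the parameters. Let $E$ be an irreducible representation of $W$, extended to $W\rtimes\langle\epsilon\rangle$. Put
$$R_E=|W|^{-1}\sum_w\operatorname{tr}(w\epsilon,E)R_w,\qquad R_E^D=(-1)^n|W|^{-1}\sum_{w,i}(-1)^i\operatorname{tr}(w\epsilon,E)\,{}^pH^iK_w.$$
Theorem 4.6 gives $(A:R^D_E)=\langle\rho_A,R_E\rangle$.

An $\epsilon$-stable two-sided cell $\mathbf c$ of $W$ determines a special unipotent class in the dual group. Let $\mathcal G_{\mathbf c}$ be the canonical quotient of the component group of its centralizer, and $\tilde{\mathcal G}_{\mathbf c}$ its extension by $\langle\epsilon\rangle$. Let $\mathfrak P_{\mathbf c}$ be the set of conjugacy classes of pairs $(x,\tau)$, where $x\in\tilde{\mathcal G}_{\mathbf c}$ lies over $\epsilon$ and $\tau$ is an irreducible representation of the centralizer of $x$ in $\mathcal G_{\mathbf c}$. This is the parameter set of [L4, 46.26, 46.27], equivariance being taken through the canonical quotient.

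We quote the classification of unipotent representations [L1, 4.23, 5.25, 13.1.3]; by [DL, 7.10] these do not depend on the isogeny type. For each $\rho$, the $E$ with $\langle\rho,R_E\rangle\neq0$ all belong to one $\epsilon$-stable cell $\mathbf c$. The $\rho$ with a given cell are indexed by $\mathfrak P_{\mathbf c}$. For $E$ in $\mathbf c$ we have $\langle\rho_{\bar x},R_E\rangle=\Delta(\bar x)\{\bar x,x_E\}$, where the sign $\Delta$, the element $x_E$ and the Fourier pairing $\{\ ,\ \}$ are those of [L1, §4]. Transporting this through Theorem 4.6, we conclude:

(a) *In any characteristic, each unipotent character sheaf $A$ on $D$ determines an $\epsilon$-stable two-sided cell $\mathbf c$, to which all $E$ with $(A:R_E^D)\ne0$ belong. The sheaves with a given cell $\mathbf c$ are in bijection with $\mathfrak P_{\mathbf c}$, in such a way that $(A_{\bar x}:R^D_E)=\Delta(\bar x)\{\bar x,x_E\}$ for $E$ in $\mathbf c$.*

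This is the classification [L4, 46.27(a)], together with the multiplicities that accompany it.
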